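# The Helmholtz decomposition in Gromov hyperbolic domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^r$-Helmholtz decomposition holds for an open interval of exponents around $2$ in every domain of $\mathbf R^n$ whose quasihyperbolic metric is Gromov hyperbolic. Neither boundedness, boundary regularity nor intersection with $L^2$ is needed, and the interval is determined exactly by the blow-ups and blow-downs of the domain. We also obtain bounded analyticity of the Stokes semigroup and a decomposition of non-decaying $BMO$ type fields. Conversely, the Gromov hyperbolic domains are precisely those in which the div–curl lemma holds against $BMO(\Omega)$.

## 1 Introduction

Let $\Omega\subsetneq\mathbf R^n$ be a domain, $n\ge2$, and let $1<r<\infty$. We write $L^r_\sigma(\Omega)$ for the $L^r$-closure of the space $C^\infty_{c,\sigma}(\Omega)$ of divergence free test fields, and $G^r(\Omega)$ for the space of gradients in $L^r(\Omega)^n$. By de Rham's theorem, $G^{r'}(\Omega)$ is the annihilator of $L^r_\sigma(\Omega)$. Fields on $\Omega$ are always extended by zero. Let $P=P_\Omega$ be the orthogonal projection of $L^2(\mathbf R^n)^n$ onto $L^2_\sigma(\Omega)$, and set
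$$N_r(\Omega):=\sup\{\|P_\Omega f\|_r \mid f\in L^2\cap L^r,\ \|f\|_r\le1\}.$$
The basic problem is to decide when $N_r(\Omega)<\infty$ and
$$L^r(\Omega)^n=L^r_\sigma(\Omega)\oplus G^r(\Omega).\tag{1}$$

The answer is positive for all $r$ in smooth domains of several prescribed shapes, such as bounded, exterior and aperture domains, cylinders and layers [Gal], [Far]. It is also positive in bounded convex domains [GS]. Bounded and exterior Lipschitz domains admit (1) at least for $3/2\le r\le3$ [FMM], [TW]. On the other hand, (1) fails for some $r$ in a smooth planar domain asymptotic to a reentrant sector [Bog].

For general unbounded domains with uniformly smooth boundary, Farwig, Kozono and Sohr [FKS] therefore replaced $L^r$ by $L^r\cap L^2$ or $L^r+L^2$. Giga and Gu reached the endpoint of that theory. Let $d(x)=d_\Omega(x):=\operatorname{dist}(x,\mathbf R^n\setminus\Omega)$, let $[f]_{BMO}$ be the supremum of the mean oscillation over all balls in $\Omega$, and put
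$$[f]_{vBMO}:=[f]_{BMO}+\sup_{z\in\partial\Omega,\ \rho>0}\rho^{-n}\int_{\Omega\cap B(z,\rho)}|\nabla d\cdot f|.$$
They proved that $P$ is bounded on $vBMO\cap L^2$ if $\Omega$ is uniformly $C^3$ and $n\ge3$ [GG, Theorem 1].

In these results the $L^2$ norm controls all large scales, so the shape of $\Omega$ at infinity plays no role. The purpose of this paper is to find a geometric condition under which that norm can be removed.

The quasihyperbolic distance $k(x,y)$ is the infimum of $\int_\gamma ds/d$ over curves $\gamma\subset\Omega$ from $x$ to $y$. Put $(x|y)_z:=\frac12(k(x,z)+k(y,z)-k(x,y))$. We call $\Omega$ *$\delta$-hyperbolic* if
$$(x|y)_z\ge\min\{(x|y')_z,(y'|y)_z\}-\delta\qquad\text{for all }x,y,y',z\in\Omega,$$
and *Gromov hyperbolic* if this holds for some $\delta\ge1$.

This class contains all uniform domains, their quasiconformal images, and all simply connected proper subdomains of the plane [BHK]. It thus includes bounded and exterior Lipschitz domains, Lipschitz epigraphs, cylinders and paraboloids. It also includes domains with cusps, fractal boundaries or infinitely many outlets.

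For an open set $U\ne\mathbf R^n$, possibly empty or disconnected, we write $\Omega_j\to U$ if $d_{\Omega_j}\to d_U$ locally uniformly. A convergent subsequence exists whenever $d_{\Omega_j}(0)$ is bounded. A *limit domain* of $\Omega$ is a component of a limit of $(\Omega-z_j)/\rho_j$, where $z_j\in\mathbf R^n$ and either $\rho_j\to0$ or $\rho_j\to\infty$. We can now state the main theorem.

**Theorem 1.** *Let $\Omega$ be $\delta$-hyperbolic.*

1. *There is a single linear operator $Q$ which, for every $1<r<\infty$, projects $L^r(\Omega)^n$ onto $G^r(\Omega)$ with norm at most $C(n,\delta,r)$. In particular, $G^r(\Omega)$ and $L^r_\sigma(\Omega)$ are always complemented.*
2. *There is $r_0\in[2+\varepsilon,\infty]$, where $\varepsilon=\varepsilon(n,\delta)>0$, such that $N_r(\Omega)<\infty$ if and only if $r_0'<r<r_0$. The decomposition (1) holds for these $r$.*
3. *$N_r(\Omega)<\infty$ if and only if $\sup_DN_r(D)<\infty$, where $D$ ranges over the limit domains of $\Omega$.*

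Here are two consequences of part 3. If a hyperbolic domain is uniformly $C^2$ and $d$ is bounded, its limit domains are half spaces. Hence (1) holds for all $r$, however the domain branches.

Next, consider a $C^1$ domain consisting of a bounded part and finitely many disjoint outlets $\{|x'|<g(x_n)\}$ with $g'\to0$. It is a quasiconformal image of a bounded Lipschitz domain, and its limit domains are half spaces and circular cylinders. Again (1) holds for all $r$, whether the outlets widen, shrink or oscillate.

The method also applies to the Stokes operator $A$, defined by the form $\int\nabla u:\nabla\bar u$ on $W^{1,2}_{0,\sigma}(\Omega)$, the $W^{1,2}$-closure of $C^\infty_{c,\sigma}(\Omega)$.

**Theorem 2.** *Let $\Omega$ be Gromov hyperbolic, $r_0'<r<r_0$ and $|1/r-1/2|<1/n$. Then for every $\theta<\pi$ there is $C$ such that*
$$\|\lambda(\lambda+A)^{-1}Pf\|_r\le C\|f\|_r\qquad(\lambda\ne0,\ |\arg\lambda|\le\theta,\ f\in L^2\cap L^r).$$
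*Thus $e^{-tA}$ extends to a bounded analytic $C_0$-semigroup on $L^r_\sigma(\Omega)$.*

Earlier results concern Lipschitz domains with compact boundary [Sh2], [Sh3], [TW], or uniformly smooth domains with estimates that are local in time [FKS], [GHHS].

Hyperbolicity is not necessary for (1) alone, since a layer in $\mathbf R^3$ is not hyperbolic. It is, however, exactly what is needed for the two summands of (1) to interact with $BMO$ as they do in the whole space [CLMS].

**Theorem 3.** *For an arbitrary domain $\Omega\subsetneq\mathbf R^n$ the following are equivalent.*

- *(a) $\Omega$ is Gromov hyperbolic.*
- *(b) For every $1<r<\infty$ there is $C$ such that, for all bounded $b$, all $u\in L^{r'}_\sigma(\Omega)$ and all $\nabla p\in G^r(\Omega)$,*
$$\Big|\int_\Omega b\,u\cdot\nabla p\Big|\le C[b]_{BMO}\|u\|_{r'}\|\nabla p\|_r.\tag{2}$$
- *(c) Estimate (2) holds for $r=n$.*

In particular, a planar domain is Gromov hyperbolic if and only if $\|bP-Pb\|_{L^2\to L^2}\le C[b]_{BMO}$ for all bounded $b$. Theorem 3 may be compared with Jones's characterization of uniform domains by the extension of $BMO$ [Jon].

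Finally we return to the setting of [GG]. Let $vbmo(\Omega)$ be the space with norm $[f]_{vBMO}+\sup_x\|f\|_{L^1(B(x,1))}$. It contains all bounded fields. Let $vbmo_\sigma(\Omega)$ consist of its elements that are orthogonal to every field in $G^2(\Omega)$ with bounded support.

**Theorem 4.** *Let $\Omega$ be a Gromov hyperbolic uniformly $C^3$ domain, $n\ge3$. If $d$ is bounded, every $f\in vbmo(\Omega)$ has a unique decomposition $f=f_0+\nabla p$ with $f_0\in vbmo_\sigma(\Omega)$, and*
$$\|f_0\|_{vbmo}+\|\nabla p\|_{vbmo}\le C\|f\|_{vbmo}.$$
*If $d$ is unbounded, $P$ is not bounded in the norm of $vbmo(\Omega)$.*

Let us describe the strategy. In [FKS] and [GG], a solenoidal field is cut off on a small ball and its divergence is repaired by the Bogovskiĭ operator. We show that in a hyperbolic domain this can be done on every ball $B$, with scale invariant bounds, although $\Omega\cap B$ may have no regularity at all.

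The key is a splitting of each solenoidal field into solenoidal pieces supported in quasihyperbolic balls of a fixed radius (Corollary 8). This is an analogue, for vector fields, of the decomposition of mean zero functions on John domains [DRS]. We obtain it by duality from a potential which is integrated along geodesics from a base point.

Several ingredients have predecessors. Lemma 5 is a version of the separation and Gehring–Hayman properties of [BHK] and [BB], proved by a modulus argument of the kind used there. These properties were used in [KRZ] to build partitions of unity for a density theorem. The real variable argument in Section 3.3 follows [CP] and [Sh1].

In the plane, Hedenmalm [Hed] found a universal interval of exponents for the closely related Bergman projection on simply connected domains. Stability of planar Neumann problems under convergence of domains was proved in [CD]. Those works use conformal maps or conjugate functions, which are not available here.

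The paper is arranged as follows. Section 2 develops the localization and proves Theorem 1(1). Section 3 proves the rest of Theorem 1, and Theorem 2. Section 4 proves Theorems 3 and 4.

## 2 Localization of solenoidal fields

Until Section 4.2, $\Omega$ is $\delta$-hyperbolic. In this section, constants depend only on $n$, $\delta$ and the exponents involved.

### 2.1 Whitney balls

The space $(\Omega,k)$ is geodesic [GO], and
$$\log\Big(1+\frac{|x-y|}{d(x)}\Big)\le k(x,y)\le-\log\Big(1-\frac{|x-y|}{d(x)}\Big),\tag{3}$$
where the upper bound requires $|x-y|<d(x)$. In particular $d(y)\le e^{k(x,y)}d(x)$.

Fix a maximal $\frac1{20}$-separated set $V$ in $(\Omega,k)$, and put $B_v:=B(v,d(v)/2)$ for $v\in V$. By (3), the balls $\frac18B_v$ cover $\Omega$, and $k(v,\cdot)<1$ on $B_v$. A $k$-ball of radius $T$ contains at most $C(n,T)$ points of $V$. Let $\varphi=(\varphi_v)$ be a smooth partition of unity with $\operatorname{supp}\varphi_v\subset\frac12B_v$ and $|\nabla\varphi_v|\le C/d(v)$.

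We call $v,w$ *neighbors* if $\frac12B_v$ meets $\frac12B_w$. In that case $|B_v\cap B_w|\ge c\,d(v)^n$. Following a geodesic, any two points of $V$ at distance at most $T$ can be joined by a chain of at most $C(n,T)$ neighbors.

### 2.2 A separation property

**Lemma 5.** *There is $M$ with the following property. If $(x|y)_z\le\delta+1$ and $k(x,y)\ge1$, then every rectifiable curve $\alpha\subset\Omega$ from $x$ to $y$ has length at least $d(z)/M$ inside $B(z,Md(z))$.*

*Proof.* Normalize $d(z)=1$ and put $\epsilon=1/(2\delta)$. Let $g$ be the distance from $x$ for the length element $e^{-\epsilon k(z,\cdot)}ds/d$.

*Step 1.* We show that $g(y)\ge c_0:=e^{-2}/2$. Take a curve from $x$ to $y$ of weighted length $\ell$. Bisect it repeatedly in weighted length, always keeping a half whose endpoints have the smaller Gromov product at $z$. The endpoints of the $i$-th arc satisfy $(x_i|y_i)_z\le(i+1)\delta+1$.

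Let $i\ge1$ be the first index with $k(x_i,y_i)<1$. Then $k(z,x_i)\le(i+1)\delta+2$. The preceding arc contains $x_i$ and has $k$-length at least $1$. Hence
$$2^{1-i}\ell\ge e^{-\epsilon((i+1)\delta+3)}\ge e^{-i/2-2},$$
which gives $\ell\ge c_0$.

*Step 2.* For a Lipschitz function $h$, let $\bar h(\xi)$ be its mean over $B(\xi,d(\xi)/2)$. We claim that
$$\min_{\xi\in\alpha}|\bar h(\xi)-\bar h(z)|\le C\|\nabla h\|_n.\tag{4}$$
Choose $\xi_i\in\alpha$ with $g(\xi_i)=ic_0/J$ for $1\le i\le J$, and geodesics $[z,\xi_i]$. Let $\mu_v$ be the fraction of these geodesics that meet $\frac12B_v$.

If $[z,\xi_i]$ meets $\frac12B_v$, integration along its remaining part gives $|g(\xi_i)-g(v)|\le Ce^{-\epsilon k(z,v)}$. Since $\alpha$ is compact, the relevant $v$ lie in a finite set independent of $J$. For large $J$ we therefore have $\mu_v\le Ce^{-\epsilon k(z,v)}$. Moreover $\sum_{j\le k(z,v)<j+1}\mu_v\le C$ for each $j$. Hence $\sum_v\mu_v^{n'}\le C$.

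Poincaré's inequality along chains of neighbors now yields
$$\frac1J\sum_i|\bar h(\xi_i)-\bar h(z)|\le C\|\nabla h\|_n+C\sum_v\mu_v\|\nabla h\|_{L^n(B_v)}\le C\|\nabla h\|_n.$$

*Step 3.* Suppose $\alpha$ misses $B(z,4R)$ with $R>1$. Applying (4) to $h=\min\{\log^+|\cdot-z|,\log R\}$ gives $\log R\le C(\log R)^{1/n}$. Thus $\operatorname{dist}(z,\alpha)\le C$.

Suppose next that $\eta:=\operatorname{diam}\alpha<1/12$. Since $k(x,y)\ge1$, (3) gives $d(x)\le2\eta$. The averaging balls centered on $\alpha$ then lie in $B(x,3\eta)$, whereas $B(z,1/2)$ misses $B(x,1/4)$. Applying (4) to
$$h=\min\Big\{\log^+\frac{|\cdot-x|}{3\eta},\ \log\frac1{12\eta}\Big\}$$
gives $\eta\ge c$. The bounds for the distance and the diameter prove the lemma. ∎

### 2.3 Partitions of unity

Fix $o\in V$. For each $x\in\Omega$ choose a unit speed geodesic $\gamma_x$ from $o$ to $x$, and put $\gamma_x(s)=x$ for $s\ge k(o,x)$. Set $L:=6\delta+3$.

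**Lemma 6.** *There are finite, locally Lipschitz partitions of unity $\psi^j=(\psi^j_v)_{v\in V}$ on $\Omega$, $j=0,1,\dots$, such that $\psi^0$ is constant and*

- *(a) $\psi_v^j(x)>0$ implies $k(v,\gamma_x(j))\le L$;*
- *(b) $\psi^j(x)=\varphi(x)$ if $j>k(o,x)+L$;*
- *(c) $|\nabla\psi^j_v|\le Cd(v)^{-1}1_{B(v,Cd(v))}$ almost everywhere.*

*Proof.* Put $\psi^0_o=1$. For $j\ge1$ let
$$X^j_v:=\{y\mid k(o,y)\ge j,\ \gamma_y(j)\in B_v\},$$
$$\zeta_v^j(x):=\Big(1-\frac M{d(v)}\inf_\alpha\int_\alpha1_{B(v,Md(v))}\,ds\Big)_+,$$
where $\alpha$ runs over curves in $\Omega$ from $x$ to $X^j_v$. We set $\zeta_v^j=0$ if $X^j_v$ is empty. The function $\zeta^j_v$ is locally Lipschitz and satisfies the bound in (c).

Suppose $\zeta^j_v(x)>0$. By Lemma 5 there is $y\in X_v^j$ with $k(x,y)<1$ or $(x|y)_v>\delta+1$. We have $(o|y)_v\le1$. The triangle inequality in the first case, and hyperbolicity in the second, give $(o|x)_v\le\delta+1$.

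By continuity there is $\xi=\gamma_x(s)$, $s\le k(o,x)$, with $(o|\xi)_v=(\xi|x)_v$. Each of these products is at most $(o|x)_v+\delta$, and their sum is $(o|x)_v+k(v,\xi)$. Thus $k(v,\xi)\le3\delta+1$. Since $|k(o,v)-j|\le1$, we get $|s-j|\le3\delta+2$. We have shown that
$$\zeta^j_v(x)>0\ \Longrightarrow\ k(v,\gamma_x(j))\le L\ \text{ and }\ j\le k(o,x)+L.\tag{5}$$

Let $\tilde\psi^j_v=\zeta^j_v+\varphi_v$ if $k(o,v)\le j+1$, and $\tilde\psi^j_v=0$ otherwise. Their sum is at least $1$: the $\varphi_v$ ensure this where $k(o,x)\le j$, and the $\zeta^j_v$ elsewhere. Divide by this sum to define $\psi^j_v$.

Properties (a) and (b) follow from (5) and the location of the supports of the $\varphi_v$. By (a), all indices active at a given point are within distance $2L$ of one another. This gives (c). ∎

### 2.4 A projection onto gradient fields

Let $W_v$ be the union of the balls $B_w$ for which $w$ can be reached from $v$ in at most $m$ steps between neighbors. Let $S_v=B(v,M_1d(v))\supset W_v$. The constants $m$ and $M_1$ are fixed sufficiently large in terms of $n$ and $\delta$.

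The sets $W_v$ have bounded overlap, and $d\simeq d(v)$ on $W_v$. Each $W_v$ is a connected union of boundedly many comparable balls with substantial overlaps. Hence the Poincaré inequality and the Bogovskiĭ operator are available on $W_v$ with uniform scale invariant constants [Gal, Theorem III.3.1].

**Proposition 7.** *There are linear operators $R_v$, independent of $r\in(1,\infty)$, such that:*

- *(a) $R_vf$ depends only on $f|_{W_v}$, vanishes outside $S_v$, and is zero if $f$ is a gradient on $W_v$;*
- *(b) $\big\|\sum_v|R_vf_v|\big\|_r^r\le C\sum_v\|f_v\|^r_{L^r(W_v)}$ for every family $(f_v)$;*
- *(c) $Qf:=f-\sum_vR_vf$ belongs to $G^r(\Omega)$ for every $f\in L^r(\Omega)^n$.*

*Proof.* Let $\nabla h_v$ be the gradient part of $f$ in the Helmholtz decomposition on the ball $B_v$, with $h_v$ of mean zero. For neighbors $v,w$, let $F(v,w)$ be the mean of $h_v-h_w$ over $B_v\cap B_w$. For every other unordered pair fix a shortest chain, and define $F$ by summing along it.

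Then $F$ is antisymmetric. If $f=\nabla p$ on the balls of the chain, then
$$F(v,w)=p_{B_w}-p_{B_v},\tag{6}$$
where subscripts denote means. Extend $F$ bilinearly to finitely supported families indexed by $V$, and define
$$\Phi:=\sum_v\varphi_vh_v+\sum_{j\ge0}F(\psi^j,\psi^{j+1}).$$
The second sum is locally finite, by Lemma 6(b) and $F(\varphi,\varphi)=0$. Differentiating and shifting an index, we obtain
$$\nabla\Phi=\sum_v\nabla(\varphi_vh_v)+F(\varphi,\nabla\varphi)+\sum_{j\ge1}\big\{F(\psi^{j-1},\nabla\psi^j)+F(\nabla\psi^j,\psi^{j+1})\big\}.$$
Since $\sum_v\nabla\varphi_v=\sum_v\nabla\psi^j_v=0$, this equals $f-\sum_vR_vf$, where
$$-R_vf:=\varphi_v(\nabla h_v-f)+\varphi_v\sum_w\big(h_w-h_v+F(v,w)\big)\nabla\varphi_w+\sum_{j\ge1}c^j_v\nabla\psi_v^j,\tag{7}$$
$$c^j_v:=F(\psi^{j-1},v)+F(v,\psi^{j+1})+F(\psi^{j+1},\psi^{j-1}).$$
This proves (c) once (b) is known.

Where $\psi^j_v>0$, all indices entering $c_v^j$ are within distance $2L+1$ of $v$. For large $m$, the balls of all chains involved therefore lie in $W_v$. Thus (a) follows from (6) and Lemma 6(c).

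By antisymmetry, $c^j_v(x)=0$ if $j>k(o,x)+L+1$. Together with Lemma 6(a), this shows that only indices with $|j-k(o,v)|\le2L+1$ contribute to (7). The last sum in (7), for $f=f_v$, is therefore bounded by $Ca_v1_{S_v}$, where
$$a_v:=d(v)^{-n/r}\|f_v\|_{L^r(W_v)}.$$
The other terms are supported in $B_v$ and have $L^r$ norm at most $C\|f_v\|_{L^r(W_v)}$.

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. For $0\le g\in L^{r'}(\mathbf R^n)$,
$$\sum_va_v\int_{S_v}g\le C\sum_va_v\int_{B_v}\mathcal Mg\le C\Big(\sum_va_v^r|B_v|\Big)^{1/r}\|g\|_{r'}.$$
This proves (b). ∎

By (a), $Q$ is the identity on $G^r(\Omega)$. Also $L^r_\sigma(\Omega)=\ker Q^*$. Theorem 1(1) follows.

**Corollary 8.** *Let $u\in L^r_\sigma(\Omega)$ and $u_v:=R_v^*u$. Then $u_v$ is divergence free in $\mathbf R^n$, vanishes outside $W_v$, and depends only on $u|_{S_v}$. Moreover*
$$u=\sum_vu_v,\qquad\sum_v\|u_v\|_r^r\le C\|u\|_r^r.$$
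*The last inequality holds for every $u\in L^r(\Omega)^n$.*

*Proof.* Take adjoints in Proposition 7 and use $Q^*u=0$. ∎

### 2.5 Cutting off at an arbitrary scale

**Proposition 9.** *There is $\Lambda_0$ with the following property. Let $\beta$ be a compactly supported Lipschitz function on $\mathbf R^n$, and let $Y$ be the union of the balls $B(y,\Lambda_0d(y))$ with $y\in\Omega\cap\operatorname{supp}\nabla\beta$. There is a linear operator $E_\beta$ such that $u\mapsto\beta u-E_\beta u$ preserves $L^2_\sigma(\Omega)$ and $W^{1,2}_{0,\sigma}(\Omega)$. The field $E_\beta u$ vanishes outside $Y$, and for $1<s<\infty$,*
$$\|E_\beta u\|_s\le C\|d\,\nabla\beta\|_\infty\|u\|_{L^s(Y)},\qquad\|\nabla E_\beta u\|_s\le C\|\nabla\beta\|_\infty\|u\|_{L^s(Y)}.$$

*Proof.* The function $u_v\cdot\nabla\beta$ has integral zero. Let $\mathcal B_v$ be the Bogovskiĭ operator of $W_v$, and put
$$E_\beta u:=\sum_v\mathcal B_v(u_v\cdot\nabla\beta).$$
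For large $\Lambda_0$, every nonzero term has $S_v\subset Y$. The estimates follow from bounded overlap and Corollary 8 applied to $1_Yu$. Each field $\beta u_v-\mathcal B_v(u_v\cdot\nabla\beta)$ is divergence free with compact support in $\Omega$, so their sum belongs to $L^2_\sigma(\Omega)$.

If $u\in C^\infty_{c,\sigma}(\Omega)$, the contributing $v$ lie in a bounded set. They also satisfy $d(v)\ge c(u)>0$, because $S_v$ must meet $\operatorname{supp}u$. The sum is then finite, and $\beta u-E_\beta u\in W^{1,2}_{0,\sigma}(\Omega)$ by mollification. The general case follows by continuity. ∎

Write $\langle u\rangle_{s,B}:=(|B|^{-1}\int_B|u|^s)^{1/s}$. For a ball $B$ of radius $\rho$, fix $\chi\in C_c^\infty(2B)$ with $0\le\chi\le1$, $\chi=1$ on $B$ and $|\nabla\chi|\le C/\rho$.

If $3B\not\subset\Omega$, then $d\le5\rho$ on $2B$, and we put $E=E_\chi$. If $3B\subset\Omega$, we define $Eu$ by applying the Bogovskiĭ operator of $2B$ to $u\cdot\nabla\chi$. In both cases $Eu$ vanishes outside $\Lambda B$, where $\Lambda:=2+5\Lambda_0$, and Sobolev's inequality gives
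$$\rho\langle\nabla Eu\rangle_{s,\Lambda B}+\langle Eu\rangle_{q,\Lambda B}\le C\langle u\rangle_{s,\Lambda B}\qquad\text{if }\ \frac1s-\frac1q<\frac1n.\tag{8}$$

## 3 Boundedness of the Helmholtz projection in $L^r$

We treat the projection and the resolvent together. Fix $\theta<\pi$. For $\kappa=0$ or $|\arg\kappa|\le\theta$, let $T_\kappa:=(1+\kappa A)^{-1}P$, so that $T_0=P$. The field $u=T_\kappa f$ satisfies
$$\int u\cdot\phi+\kappa\,\nabla u:\nabla\phi=\int f\cdot\phi\qquad(\phi\in W^{1,2}_{0,\sigma}(\Omega)).\tag{9}$$
When $\kappa=0$, terms containing $\kappa$ are omitted and $\phi\in L^2_\sigma(\Omega)$ is allowed. For $a,a'\ge0$ we have
$$|a+\kappa a'|\ge c_\theta(a+|\kappa|a').\tag{10}$$
In particular $\|u\|_2+|\kappa|^{1/2}\|\nabla u\|_2\le C\|f\|_2$. Constants may now depend on $\theta$.

### 3.1 Local estimates

Testing (9) with $\beta\bar u-E_\beta\bar u$ gives
$$\int\beta(|u|^2+\kappa|\nabla u|^2)=\int u\cdot E_\beta\bar u+\int f\cdot(\beta\bar u-E_\beta\bar u)+\kappa\int\nabla u:(\nabla E_\beta\bar u-\bar u\otimes\nabla\beta).\tag{11}$$
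For a ball $B$ of radius $\rho\ge|\kappa|^{1/2}$, this implies
$$|\kappa|\,\|\nabla u\|^2_{L^2(B)}\le CH,\qquad H:=\|u\|^2_{L^2(2B)}+\|f\|^2_{L^2(2B)}.\tag{12}$$

Indeed, if $B'$ has radius $\rho'$ and $\Lambda B'\subset2B$, then (8), (10) and (11) give, for every $\eta>0$,
$$|\kappa|\,\|\nabla u\|^2_{L^2(B')}\le\eta|\kappa|\,\|\nabla u\|^2_{L^2(\Lambda B')}+C_\eta(\rho/\rho')^2H.$$
Let $Z$ be the supremum of $(\rho'/\rho)^2|\kappa|\|\nabla u\|^2_{L^2(B')}$ over balls with $2B'\subset2B$. Cover each such $B'$ by boundedly many balls of radius $\rho'/(2\Lambda)$ centered in it. We find $Z\le C\eta Z+C_\eta H$, and (12) follows.

Next let $g\in C_c^\infty(B)^n$ and $g_0=T_\kappa g$. Test the equation for $g_0$ with $\chi u-Eu$, and that for $u$ with $\chi g_0-Eg_0$. Subtraction gives
$$\int u\cdot g=\int Eu\cdot(g-g_0)+\int u\cdot Eg_0+\int f\cdot(\chi g_0-Eg_0)+\mathcal R.\tag{13}$$
The terms $\kappa\chi\nabla u:\nabla g_0$ cancel. Hence, with norms taken in $L^2(\Lambda B)$,
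$$|\mathcal R|\le C|\kappa|\rho^{-1}\big(\|u\|\,\|\nabla g_0\|+\|\nabla u\|\,\|g_0\|\big).$$

**Lemma 10.** *Suppose $q\ge2$ and $N_q(\Omega)\le N$. If $1<s\le q$ and $1/s-1/q<1/n$, then for all balls $B$ and all $f\in L^2$,*
$$\langle Pf\rangle_{q,B}\le CN\big(\langle Pf\rangle_{s,\Lambda B}+\langle f\rangle_{q,\Lambda B}\big).\tag{14}$$
*Moreover, $N_{q_1}(\Omega)\le N'$ for some $q_1>q$ and $N'$ depending only on $n,\delta,q,N$.*

*Proof.* Use (13) with $\kappa=0$. By symmetry of $P$ we have $\|g_0\|_{q'}\le N\|g\|_{q'}$. Estimate (8) controls $Eu$ in $L^q$ by $u$ in $L^s$, and $Eg_0$ in $L^{s'}$ by $g_0$ in $L^{q'}$. This proves (14).

Now let $f\in C_c^\infty(\mathbf R^n)^n$ and take $1/s=1/q+1/(2n)$. Gehring's lemma [Gia, Chapter V, Proposition 1.1] improves (14) to
$$\langle Pf\rangle_{q_1,B}\le C\big(\langle Pf\rangle_{q,\Lambda B}+\langle f\rangle_{q_1,\Lambda B}\big)$$
for some $q_1>q$. Multiply by $|B|^{1/q_1}$ and let $B$ exhaust $\mathbf R^n$. The first term on the right tends to zero because $Pf\in L^q$. ∎

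*Proof of Theorem 1(2).* By interpolation and duality, the exponents with $N_r(\Omega)<\infty$ form an interval which contains $2$ and is invariant under $r\mapsto r'$. Lemma 10 shows that it is open and gives the lower bound for $r_0$.

Let $r$ be in this interval and extend $P$ to $L^r$. Applying $Q$ to test fields shows that $G^2\cap G^s$ is dense in $G^s$ for every $s$. Hence $P$ vanishes on $G^r$. Its range annihilates $G^{r'}$ and so lies in $L^r_\sigma$. By continuity, $P$ is the identity on $L^r_\sigma$, and $I-P$ maps $L^r(\Omega)^n$ into $G^r$. This is (1). ∎

### 3.2 Convergence of domains

We define $P_U$ and $N_q(U)$ for open sets as for domains. Then $N_q(U)$ is the supremum of $N_q$ over the components of $U$. In this subsection the $\Omega_j$ are $\delta$-hyperbolic, $d_j=d_{\Omega_j}$, $\kappa_j\to0$, and $T_j$ is the operator $T_{\kappa_j}$ of $\Omega_j$.

**Lemma 11.** *If $\Omega_j\to U$, then every component of $U$ is $\delta$-hyperbolic, and $T_jg\to P_Ug$ in $L^2$ for every $g\in L^2$. In particular, $N_q(U)\le\liminf N_q(\Omega_j)$.*

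*Proof.* Let $x,y$ lie in a component $D$. Every curve in $D$ eventually lies in $\Omega_j$, so $\limsup k_{\Omega_j}(x,y)\le k_D(x,y)$. By (3), the $\Omega_j$-geodesics from $x$ to $y$ then stay in a bounded set, and $d_j\ge c>0$ along them. They therefore lie in $D$ for large $j$, and $d_j/d_D\to1$ uniformly on them. Thus $k_{\Omega_j}(x,y)\to k_D(x,y)$, and $D$ is $\delta$-hyperbolic.

We next show that a weak limit $u$ of fields $u_j\in L^2_\sigma(\Omega_j)$ lies in $L^2_\sigma(U)$. Given $\eta>0$, let $u_j^\eta$ be the sum of those pieces $(u_j)_v$ of Corollary 8 for which $d_j(v)\ge\eta$ and $W_v$ meets $B(0,1/\eta)$. These fields are divergence free and bounded in $L^2$, uniformly in $j$ and $\eta$. For fixed $\eta$ and large $j$, they are supported in a fixed compact subset of $U$. Any weak limit point $u^\eta$ is therefore in $L^2_\sigma(U)$.

Each piece has integral zero, being divergence free with compact support. Poincaré's inequality on $W_v$ gives
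$$\Big|\int(u_j-u_j^\eta)\cdot\phi\Big|\le C\eta\|u_j\|_2\|\nabla\phi\|_2\qquad(\phi\in C_c^\infty(B(0,1/\eta))^n).$$
Hence $u^\eta\rightharpoonup u$ as $\eta\to0$, and $u\in L^2_\sigma(U)$.

Apply this to $u_j=T_jg$. Testing (9) with $C^\infty_{c,\sigma}(U)$ identifies the weak limit as $u=P_Ug$. Also
$$\|u_j\|_2^2+\kappa_j\|\nabla u_j\|_2^2=\int g\cdot\bar u_j\to\|u\|_2^2.$$
Thus $\|u_j-u\|_2^2+\kappa_j\|\nabla u_j\|^2_2\to0$, and (10) gives strong convergence. The last assertion follows from Fatou's lemma with $\kappa_j=0$. ∎

**Lemma 12.** *Let $B=B(0,1)$, $2\le s<q<\infty$ and $1/s-1/q<1/n$. Assume $N_q(U)\le N$ for every subsequential limit $U$ of $\Omega_j$. Let $u_j=T_jf_j$, where $f_j\in L^2$ vanishes on $2\Lambda B$ and $\langle u_j\rangle_{s,2\Lambda B}\le1$. Then a subsequence of $u_j$ converges in $L^2(B)$ to a field $u$ with $\langle u\rangle_{q,B}\le C(1+N)$.*

*Proof.* We may assume $u_j\rightharpoonup u$ in $L^2(2\Lambda B)$. By (12), $|\kappa_j|^{1/2}\nabla u_j$ is bounded in $L^2(\Lambda B)$.

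Suppose a ball $B'\subset2B$ lies in $\Omega_j$ for all large $j$. By (9), $u$ is a divergence free gradient in $B'$, hence harmonic. Take $0\le\beta\in C_c^\infty(B')$, and use in (11) the corrector given by the Bogovskiĭ operator of a slightly smaller ball. This corrector is compact on $L^2$ and independent of $j$. The right side of (11) therefore tends to $\int u\cdot E_\beta\bar u=\int\beta|u|^2$. By (10), $u_j\to u$ in $L^2_{\rm loc}(B')$.

This proves the lemma if $3B\subset\Omega_j$ for infinitely many $j$. Otherwise we may assume $\Omega_j\to U$, and we have strong convergence on compact subsets of $U\cap2B$.

For small $\eta$, let $\ell(t)$ equal $1$ for $t\le\eta^2$, vanish for $t\ge\eta$, and be affine in $\log t$ in between. The function $\beta=\chi\,\ell(d_j)$ satisfies $d_j|\nabla\beta|\le C/|\log\eta|$ and $|\nabla\beta|\le C_\eta$. Proposition 9 and (11) give
$$\limsup_j\int_{B\cap\{d_j\le\eta^2\}}|u_j|^2\le\frac C{|\log\eta|}.$$
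Consequently $\limsup\|u_j\|_{L^2(B)}\le\|u\|_{L^2(B)}$, so the convergence is strong in $L^2(B)$.

Finally, for $g\in C_c^\infty(B)^n$, (13) and (8) give
$$\Big|\int u_j\cdot g\Big|\le C\big(\|g\|_{q'}+\|T_jg\|_{L^{q'}(\Lambda B)}\big)+C|\kappa_j|^{1/2}\|g\|_2.$$
Since $q'<2$, Lemma 11 shows that $\|T_jg\|_{L^{q'}(\Lambda B)}$ tends to $\|P_Ug\|_{L^{q'}(\Lambda B)}\le N\|g\|_{q'}$. The bound for $u$ follows. ∎

### 3.3 Passing from balls to the whole domain

Put $m_\rho u(x):=\langle u\rangle_{2,B(x,\rho)}$.

**Lemma 13.** *Given $2<r<q$ and $K,C_1\ge1$, there are $\eta>0$ and $C$ with the following property. Let $T$ be a linear operator on $L^2(\mathbf R^n)^n$ of norm at most $C_1$, and let $0<\rho_1<\rho_2<\infty$. Suppose that for every ball $B$ with radius in $[\rho_1,\rho_2]$, and every $f\in L^2$ vanishing on $KB$, there is a field $u^B$ with*
$$\langle Tf-u^B\rangle_{2,B}\le\eta\langle Tf\rangle_{2,KB},\qquad\langle u^B\rangle_{q,B}\le C_1\langle Tf\rangle_{2,KB}.\tag{15}$$
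*Then $\|m_{\rho_1}Tf\|_r\le C\|f\|_r+C\|m_{K\rho_2}Tf\|_r$ for all $f\in L^2\cap L^r$.*

*Proof.* Put
$$u=Tf,\qquad u^*=\sup_{\rho_1\le\rho\le\rho_2}m_\rho u,\qquad G=\sup_\rho m_\rho f+m_{K\rho_2}u.$$
The function $u^*$ is bounded and in weak $L^2$, hence in $L^r$. For $\tau>0$ and $a\ge1$ let $X=\{u^*>a\tau,\ G\le\eta\tau\}$.

For $x\in X$, let $\rho_x$ be the largest $\rho\in[\rho_1,K\rho_2]$ with $m_\rho u(x)\ge\tau$. If $\eta\le(5K)^{-n/2}$, then $\rho_x\le\rho_2/5$. By Vitali's lemma, choose disjoint balls $B_i$ among the $B(x,\rho_x)$ so that each $B(x,\rho_x)$ lies in some $5B_i$. Then $B_i\subset\{u^*\ge2^{-n/2}\tau\}$. Also $\langle u\rangle_{2,5KB_i}\le\tau$ and $\langle f\rangle_{2,5KB_i}\le\eta\tau$.

Apply (15) to the part of $f$ outside $5KB_i$, and the $L^2$ bound to the rest. This gives $u=u'+u''$ on $5B_i$, with
$$\langle u'\rangle_{2,5B_i}\le C\eta\tau,\qquad\langle u''\rangle_{q,5B_i}\le C\tau.$$
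At $x\in X$, the averages in $u^*$ that exceed $a\tau$ have radius at most $\rho_x$. The maximal theorem therefore yields
$$|X|\le C(\eta^2a^{-2}+a^{-q})\,|\{u^*\ge2^{-n/2}\tau\}|.$$
Integrate against $\tau^{r-1}d\tau$. Choosing first $a$ large and then $\eta$ small, we absorb the term containing $u^*$ and obtain $\|u^*\|_r\le C\|G\|_r$. The maximal theorem in $L^{r/2}$ completes the proof. ∎

Note that $\|m_\rho u\|_r\le C\rho^{n/r-n/2}\|u\|_2$. The last term in Lemma 13 thus disappears as $\rho_2\to\infty$.

*Proof of Theorem 1(3).* Necessity follows from Lemma 11 and scale invariance.

For sufficiency, by duality we consider an exponent $r_1>2$ with $\sup_DN_{r_1}(D)<\infty$. The limit domains are $\delta$-hyperbolic, so Lemma 10 gives a uniform bound at some larger exponent too. Suppose $r_0\le r_1$. We can then choose
$$2\le s<r_0<r<q,\qquad\frac1s-\frac1q<\frac1n,\qquad\sup_DN_q(D)<\infty.$$

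Let $K=2\Lambda^{n+1}$. If $f$ vanishes on $KB$, then $n$ applications of (14) give
$$\langle Pf\rangle_{s,2\Lambda B}\le C\langle Pf\rangle_{2,KB}.$$
Choose $C_1$ larger than this constant times the bound in Lemma 12, and take $\eta$ from Lemma 13.

There is $R\ge K$ such that (15) holds for $T=P$ and all radii outside $(1/R,R)$. Otherwise there would be counterexamples with radii tending to $0$ or $\infty$. Rescale them to the unit ball and normalize $\langle Pf\rangle_{2,KB}=1$. The limit given by Lemma 12 would then serve as $u^B$, a contradiction.

Lemma 13 on $[R,\rho_2]$, with $\rho_2\to\infty$, gives $\|m_RPf\|_r\le C\|f\|_r$. On $[\rho_1,1/R]$, with $\rho_1\to0$, it gives
$$\|Pf\|_r\le C\|f\|_r+C\|m_{K/R}Pf\|_r.$$
Since $m_{K/R}Pf\le C(R)\,m_RPf$, we conclude that $N_r(\Omega)<\infty$. This contradicts $r>r_0$. Hence $r_1<r_0$. ∎

*Proof of Theorem 2.* By symmetry of $T_\kappa$ it suffices to treat $r>2$. Choose $q\in(r,r_0)$ with $1/2-1/q<1/n$. By Lemma 11, every limit $U$ of rescaled copies of $\Omega$ satisfies $N_q(U)\le N_q(\Omega)$.

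Rescaling a ball of radius $\rho$ to the unit ball replaces $\kappa$ by $\kappa/\rho^2$. The preceding contradiction argument, now with $s=2$, gives $R\ge1$ independent of $\kappa$ such that $T_\kappa$ satisfies (15) for all radii at least $\rho:=R|\kappa|^{1/2}$. Hence $u=T_\kappa f$ satisfies $\|m_{2\rho}u\|_r\le C\|f\|_r$.

Sobolev's inequality and (12) give
$$\langle u\rangle_{r,B(x,\rho)}\le CR\,\big(m_{2\rho}u(x)+m_{2\rho}f(x)\big).$$
Taking the $L^r$ norm in $x$ proves the resolvent estimate with $\lambda=1/\kappa$.

We have $u=Pu\in L^r_\sigma(\Omega)$. For $\phi\in C^\infty_{c,\sigma}(\Omega)$, we also have $T_\kappa\phi-\phi=\kappa T_\kappa\Delta\phi\to0$ in $L^r$ as $\kappa\to0$. The extended operators are therefore resolvents of a densely defined sectorial operator, which proves the assertion on the semigroup. ∎

## 4 Estimates involving $BMO$

### 4.1 The div–curl lemma in a hyperbolic domain

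*Proof of Theorem 3, (a)⇒(b).* Let $[b]_{BMO}\le1$, and write
$$b=b_0+\sum_v\beta_v,\qquad b_0:=\sum_v\varphi_vb_{B_v},\qquad\beta_v:=\varphi_v(b-b_{B_v}).$$
Means over neighboring balls differ by at most $C$, so $|b_0-b_{B_v}|\le C$ on $W_v$. Each $u_v$ is orthogonal to $\nabla p$. Corollary 8 gives
$$\Big|\int b_0\,u\cdot\nabla p\Big|=\Big|\sum_v\int(b_0-b_{B_v})\,u_v\cdot\nabla p\Big|\le C\|u\|_{r'}\|\nabla p\|_r.$$

Each $\beta_v$ has $BMO(\mathbf R^n)$ seminorm at most $C$. Indeed, its mean oscillation on a ball of radius $\rho\le d(v)/8$ is at most $C(1+\frac\rho{d(v)}\log\frac{d(v)}\rho)$. On larger balls we use $\|\beta_v\|_1\le|B_v|$.

By a cut-off and the Bogovskiĭ operator of an annulus, $u$ agrees on $\frac12B_v$ with a divergence free field on $\mathbf R^n$ of norm at most $C\|u\|_{L^{r'}(B_v)}$. Cutting off $p-p_{B_v}$ does the same for $\nabla p$.

In $\mathbf R^n$, the product of a divergence free $L^{r'}$ field and an $L^r$ gradient lies in the Hardy space $\mathcal H^1$, with the product bound [CLMS]. The duality of $\mathcal H^1$ and $BMO$ yields
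$$\Big|\int\beta_v\,u\cdot\nabla p\Big|\le C\|u\|_{L^{r'}(B_v)}\|\nabla p\|_{L^r(B_v)}.$$
Summing over $v$ proves (2). ∎

### 4.2 Necessity of hyperbolicity

The implication (b)⇒(c) is trivial. For the remaining one we use Bonk's detour criterion [Bon].

*If a geodesic space is not Gromov hyperbolic, there is $C_0$ such that, for arbitrarily large $T$, there are a geodesic segment $\gamma$, a point $z$ on it, and a curve $\alpha$ joining the endpoints of $\gamma$, where $\alpha$ has length at most $C_0T$ and stays at distance at least $T$ from $z$.*

*Proof of Theorem 3, (c)⇒(a).* Suppose (c) holds and $(\Omega,k)$ is not hyperbolic. Take $\gamma$ and $\alpha$ as above, with $\gamma(0)=z$. Constants below are independent of $T$.

*The solenoidal field.* Let $J=\lfloor10T\rfloor$ and $x_i=\gamma(i/20)$ for $0\le i\le J$. Complete these points to a closed chain $x_0,\dots,x_I=x_0$ with steps of $k$-length at most $1/20$. For this, use the remaining points $\gamma(i/20)$ and a chain on $\alpha$ joining its endpoints with as few points as possible.

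Then $I\le CJ$. Nonconsecutive points of the chain on $\alpha$ are $\frac1{20}$-separated, so the balls $B_i=B(x_i,d(x_i)/2)$ have bounded overlap.

Let $\sigma_i$ be the standard mollifier of integral one supported in $\frac14B_i$. Since $\sigma_{i+1}$ is supported in $\frac12B_i$, there is $\xi_i\in C_c^\infty(B_i)^n$ with
$$\operatorname{div}\xi_i=\sigma_i-\sigma_{i+1},\qquad|\xi_i|\le Cd(x_i)^{1-n}.$$
Thus $\|\xi_i\|_{n'}\le C$. The field $u=\sum_{i<I}\xi_i$ belongs to $C^\infty_{c,\sigma}(\Omega)$ and satisfies $\|u\|_{n'}\le CJ^{1/n'}$.

*The potential.* Let $\mu$ be the probability measure with density $J^{-1}\sum_{i=1}^J\sigma_i$. For small $c=c(n)$, take a Euclidean ball $B$ of least radius with $\mu(B)=c$. Covering $2B$ by smaller balls gives $\mu(2B)\le1/2$.

Choose $p\in C_c^\infty(2B)$ with $0\le p\le1$, $p=1$ on $B$ and $\|\nabla p\|_n\le C$. This scale invariant bound is where the exponent $n$ matters. Put $\bar p=\int p\,d\mu$ and $p_i=\int p\,\sigma_i$.

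We have $\int|p-\bar p|\,d\mu\ge c$. Poincaré's inequality gives
$$\sum_{i=1}^J\int|p-p_i|\sigma_i\le C\sum_{i=1}^J\|\nabla p\|_{L^n(B_i)}\le CJ^{1/n'}.$$
For large $J$ it follows that
$$\sum_{i=1}^J(p_i-\bar p)^2\ge c^2J/4.\tag{16}$$

*The $BMO$ function.* Set $b(x_i)=-\sum_{l=1}^i(p_l-\bar p)$ for $0\le i\le J$, and $b=0$ at the other points of the chain. Then $b(x_0)=b(x_J)=0$ and $|b|\le10T$. The points $x_0,\dots,x_J$ lie on a geodesic, at distance at least $T/2$ from $\alpha$. Hence $b$ is $20$-Lipschitz for $k$.

Extend $b$ to a bounded $20$-Lipschitz function on $(\Omega,k)$. The upper bound in (3) gives $[b]_{BMO}\le C$.

Since $\int\xi_i\cdot\nabla p=p_{i+1}-p_i$, summation by parts yields
$$\sum_{i=1}^J(p_i-\bar p)^2=\sum_{i<I}b(x_i)(p_{i+1}-p_i)=\int b\,u\cdot\nabla p-\sum_{i<I}\int(b-b(x_i))\,\xi_i\cdot\nabla p.$$
The first term on the right is at most $CJ^{1/n'}$ by (c). The second has the same bound, because $|b-b(x_i)|\le20$ on $B_i$. This contradicts (16) for large $T$. ∎

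Section 4.1 used hyperbolicity only through Corollary 8. The local splitting of solenoidal fields therefore also characterizes Gromov hyperbolic domains.

### 4.3 Non-decaying fields

*Proof of Theorem 4.* Assume first that $d$ is bounded.

*Exponential decay.* Let $g\in L^2$ be supported in $B(y,R_0)$, and put $u=Pg$ and $H(R)=\int_{|x-y|>R}|u|^2$. Let $\beta_R$ be the radial $1$-Lipschitz function equal to $1$ on $B(y,R)$ and to $0$ outside $B(y,R+1)$. Set $a=1+\Lambda_0\sup d$.

The field $(1-\beta_R)u+E_{\beta_R}u$ lies in $L^2_\sigma(\Omega)$ and vanishes on $B(y,R-a)$. For $R\ge R_0+a$ it is orthogonal to $g$, hence to $u$. Proposition 9 gives
$$H(R+a)\le C\big(H(R-a)-H(R+a)\big).$$
Iteration yields
$$H(R)\le Ce^{-c(R-R_0)}\|g\|_2^2.\tag{17}$$

*Existence.* Let $\|f\|_{vbmo}\le1$, and let $(\chi_i)_{i\in\mathbf Z^n}$ be a partition of unity formed by translates of a test function. In a uniformly $C^2$ domain, uniformly locally integrable $BMO$ functions extend boundedly to $\mathbf R^n$, and multiplication by Hölder functions is bounded [Gu]. With the John–Nirenberg inequality, this shows that the fields $\chi_if$ are uniformly bounded in $vBMO\cap L^2$. By [GG, Theorem 1], so are the fields $P(\chi_if)$.

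Away from $\operatorname{supp}\chi_i$, the field $P(\chi_if)$ is the gradient of a harmonic function with zero Neumann data. Local Schauder estimates and (17) give
$$|P(\chi_if)(x)|\le Ce^{-c|x-i|}\qquad(|x-i|\ge C).$$
Define $f_0:=\sum_iP(\chi_if)$. On any ball of radius at most $1+\sup d$, this is a bounded field plus boundedly many fields controlled in $vBMO\cap L^2$. Boundary averages over larger balls are controlled by the uniformly local $L^1$ norm. Hence $\|f_0\|_{vbmo}\le C$.

The series converges in $L^2$ on bounded sets. Therefore $f_0\in vbmo_\sigma(\Omega)$, and $f-f_0$ is a gradient.

*Uniqueness.* Let $f\in vbmo_\sigma(\Omega)$ be a gradient, let $g\in C_c^\infty(\Omega)^n$, and put $u=Pg$. The field $\beta_Ru-E_{\beta_R}u$ is an $L^2$-convergent sum of compactly supported solenoidal fields within a bounded set. It is thus orthogonal to $f$. So is $Q(\beta_R(g-u))$, which is a gradient with bounded support.

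By Propositions 7 and 9 and (17), the sum of these two fields differs from $\beta_Rg$ by a field supported in a ball of radius $R+C$, with $L^2$ norm $O(e^{-cR})$. Since $f$ is uniformly locally in $L^2$, letting $R\to\infty$ gives $\int f\cdot g=0$. Thus $f=0$.

*The case of unbounded $d$.* For arbitrarily large $R$ we may translate $\Omega$ so that $B(0,2R)\subset\Omega$. Let $f(x)=x_1x/|x|^2$ for $2<|x|<R$, and $f=0$ elsewhere. Then $\|f\|_{vbmo}\le C$. The kernel of $P_{\mathbf R^n}$ gives $|P_{\mathbf R^n}f|\ge c\log R-C$ on $B(0,1)$.

The difference $P_\Omega f-P_{\mathbf R^n}f$ is harmonic in $B(0,2R)$ and has $L^2$ norm $O(R^{n/2})$. It is therefore bounded on $B(0,1)$, uniformly in $R$. Hence $\|P_\Omega f\|_{vbmo}\to\infty$. ∎
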